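\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cnj}[thm]{Conjecture}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\KP}{\mathbb{KP}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ch}{\operatorname{ch}}
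\newcommand{\cs}{\operatorname{cs}}

\title[Rigidity of Besse metrics on projective spaces]{Besse metrics on projective spaces that are invariant under sign changes are standard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is an old question whether the complex, quaternionic and octonionic projective spaces carry metrics with all geodesics closed besides the symmetric ones. We show that no such metric is invariant under the finite group of sign changes. On the complex projective plane, and for metrics whose prime geodesics have equal length, invariance under complex conjugation is already enough. The main ingredient is a deformation theorem for totally geodesic real projective planes, which we obtain from holomorphic vector bundles on $\CP^2$.
\end{abstract}

\maketitle

\section{Introduction}

A Riemannian metric is called \emph{Besse} if all its geodesics are closed, and \emph{Zoll} if moreover all prime geodesics have the same length. Spheres carry infinite-dimensional families of such metrics \cite[Ch.~4]{Be}. The projective spaces $\KP^m$, $m\geq 2$, are expected to be rigid instead, but this has only been established for $\K=\R$, see \cite{Gr,Be,Pr,LiSch}:

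\begin{thm}[Green, Berger, Kazdan, Weinstein, Yang; Pries; Lin--Schmidt]\label{T:real}
Every Zoll metric on $\RP^m$ has constant curvature. For $m\neq 3$ the same is true of every Besse metric.
\end{thm}

For $m\geq4$ the second statement uses the solution of the Berger conjecture for spheres by Radeschi and Wilking \cite{RW}, and the case $m=3$ follows from the recent preprint \cite{Di}. One can read Theorem \ref{T:real} as a statement about finite symmetry: a single free isometric involution forces a Besse sphere to be round. In this form it enters the work of Amann, Lange and Radeschi \cite{ALR}, who show that all odd-dimensional Besse orbifolds are finite quotients of Besse spheres, and who point out that the rigidity of the projective spaces is open.

For $\K=\C,\mathbb H,\mathbb O$ the results we are aware of are of two kinds. Those of the first kind are infinitesimal or perturbative; see the work of Tsukamoto \cite{Ts} and Kiyohara \cite{Ki}, and the book \cite{GaGo}. Those of the second kind impose a further condition along \emph{every} geodesic. Thus Li and Song \cite{LS} treat Zoll metrics of type $\CP^m$ with an entire Grauert tube, and a proof of the Blaschke conjecture, in which all geodesics minimize up to the diameter, has been announced in \cite{OAI}.

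We prove a counterpart of Theorem \ref{T:real} in which the only extra assumption is a finite symmetry. Let $\dim_\R\K=2^k$. The \emph{group of sign changes} $\Gamma\cong\Z_2^{m+k}$ of $\KP^m$ is generated by the sign changes of the homogeneous coordinates, and by the automorphisms of $\K$ that send each standard imaginary unit to itself or to its negative.

\begin{maintheorem}\label{T:main}
Let $g$ be a smooth Besse metric on $\CP^m$ or $\mathbb{HP}^m$, $m\geq 2$, or on $\mathbb{OP}^2$. If $g$ is invariant under $\Gamma$, then it is $\Gamma$-equivariantly isometric to a multiple of the symmetric metric.
\end{maintheorem}

Equivalently, the orbifold $\KP^m/\Gamma$ has only one Besse metric up to scaling and isometry. The $\Gamma$-invariant metrics still depend on arbitrary functions of $\dim\KP^m$ variables, and we assume neither closeness to the symmetric metric, nor analyticity, nor any curvature bound. In dimension four a single totally geodesic surface can replace the group.

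\begin{maintheorem}\label{T:four}
Let $M$ be a simply connected Zoll manifold with the integral cohomology ring of $\CP^2$. If $M$ contains an embedded totally geodesic real projective plane, then $M$ is isometric to $\CP^2$ with a multiple of the Fubini--Study metric. In particular, this holds for every Zoll metric on $\CP^2$ that is invariant under complex conjugation.
\end{maintheorem}

We do not settle the rigidity problem for metrics without symmetry, since our method needs one totally geodesic real projective plane to start from. In Section \ref{S:conj} we conjecture that one such plane always suffices.

\subsection{Strategy of the proof, and organization of the paper}

Along a totally geodesic $\RP^2$ the normal Jacobi equation is a linear system all of whose solutions are periodic. Following the twistor construction of LeBrun and Mason \cite{LM} and its versions for vector bundles \cite{Ma,BP}, we encode this system in a holomorphic vector bundle $\N$ on $\CP^2$. A normalization of its second Chern number, which we call the \emph{charge}, is at least the Morse index of the closed geodesics. If the two are equal, then the Jacobi equation can be solved explicitly, and under a rank condition $H^1(\N)$ vanishes. This vanishing implies that the plane moves in a family of totally geodesic planes, large enough to contain all nearby geodesics. The statement is modelled on Kodaira's theorem on deformations of complex submanifolds \cite{Ko}. Since a smooth metric has no complexification, we prove it by means of a weighted X-ray transform, with the perturbation method of Frigyik, Stefanov and Uhlmann \cite{FSU}. A continuity argument then spreads the planes over the manifold and determines its curvature.

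Section \ref{S:prelim} collects known results and introduces the bundle $\N$. In Section \ref{S:charge} we compare charge and index, and in Section \ref{S:compute} we compute the charge in codimension at most two. Section \ref{S:deform} contains the deformation theorem. Theorems \ref{T:four} and \ref{T:main} are proved in Sections \ref{S:one} and \ref{S:main}. The construction of $\N$ and the perturbation lemma for the X-ray transform are given in Appendices \ref{A:twistor} and \ref{A:xray}.

\section{Preliminaries}\label{S:prelim}

\subsection{Periodic geodesic flows}

Manifolds are connected, and geodesics have unit speed. We call a closed Riemannian manifold $M^n$ \emph{$\pi$-periodic} if the time $\pi$ map of its geodesic flow on $T^1M$ is the identity. Then all normal Jacobi fields have period $\pi$, and the index form of a geodesic segment of length $\pi$ has constant nullity $n-1$. Hence the number $\lambda$ of conjugate points in $(0,\pi)$, counted with multiplicity, is the same for all geodesics. We call it the \emph{index} of $M$.

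By Wadsley's theorem \cite{Wa} the geodesic flow of a Besse manifold is a circle action. We also use the following two results.

\begin{thm}[\cite{GG1,Gr,Pr}]\label{T:surfaces}
Every Besse metric on $\Ss^2$ is Zoll, and every Besse metric on $\RP^2$ has constant curvature.
\end{thm}

\begin{thm}[Gromoll--Grove \cite{GG2}]\label{T:diam}
A closed simply connected manifold with the integral cohomology ring of $\CP^m$, $m\geq2$, with $\sec\geq1$ and with diameter at least $\pi/2$ is isometric to $\CP^m$ with the Fubini--Study metric.
\end{thm}

Here and below the symmetric metrics are normalized by $1\leq\sec\leq4$.

\begin{lem}\label{L:index}
Let $M^n$ be a simply connected Zoll manifold with prime geodesics of length $\pi$. If $n$ is even and $\pi_2(M)\neq0$, then $M$ has index one.
\end{lem}
\begin{proof}
The determinant of a basis of the normal Jacobi fields vanishing at time $0$ is a periodic function whose zeros have total order $n-1+\lambda$. So $\lambda$ is odd. If $\lambda\geq2$, then by Morse theory the free loop space arises from $M$ by attaching cells of dimension at least two. This is impossible, because its fundamental group is $\pi_2(M)$.
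\end{proof}

\subsection{Jacobi systems}

Let $S=\Ss^2/\pm1$ be the real projective plane of curvature one and $Y=T^1S$. We represent tangent vectors of $S$ by pairs $\pm(x,v)$ with $x\in\Ss^2\subset\R^3$ and $v\perp x$. The map $p_0\colon Y\to\Ss^2$, $p_0(x,v)=x\times v$, identifies the space of oriented geodesics of $S$ with $\Ss^2$.

\begin{dfn}
A \emph{Jacobi system} of rank $r$ is a Euclidean vector bundle $F\to S$ of rank $r$ with a metric connection $\nabla$, together with symmetric endomorphisms $R_v$ of $F_x$ that depend smoothly on $x$ and quadratically on $v\in T_xS$. We require that along every geodesic $\gamma$ all solutions of $J''+R_{\gamma'}J=0$, called \emph{Jacobi fields}, have period $\pi$.

A \emph{plane} in a $\pi$-periodic manifold $M$ is a totally geodesic isometric immersion $S\to M$. Its normal bundle with $R_v=R(\cdot,v)v$ is a Jacobi system.
\end{dfn}

The Jacobi fields form a vector bundle $E\to\Ss^2$ of rank $2r$, with symplectic form $\omega(J_1,J_2)=\langle J_1,J_2'\rangle-\langle J_1',J_2\rangle$. For $y=(x,v)\in Y$ let
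\[
\mu_0(y)\colon F_x\oplus F_x\to E_{p_0(y)}
\]
be the isomorphism that assigns to $(J,J')$ the Jacobi field with these initial values.

For $j=0,1$ let $\mathcal A_j=(\Sym^jT^*S\oplus\Sym^{j+1}T^*S)\otimes F$. We regard its elements as polynomials on the tangent planes with values in $F\oplus F$. Define $\D\colon C^\infty(\mathcal A_0)\to C^\infty(\mathcal A_1)$ and the \emph{X-ray transform} $I\colon C^\infty(\mathcal A_1)\to C^\infty(E)$ by
\begin{align*}
\D(u,w)(v)&=\big(\nabla_vu-w(v),\ (\nabla_vw)(v)+R_vu\big),\\
Ih(\gamma)&=\int_0^\pi\mu_0(\gamma'(t))\,h(\gamma'(t))\,dt.
\end{align*}
The kernel of $\D$ consists of the pairs $(u,\nabla u)$ for which $u$ restricts to a Jacobi field on every geodesic. Such a pair is determined by its value at one point.

\subsection{The twistor bundle}

Let $Z=\mathbb P(TS\otimes\C)$, let $Z_\R=\mathbb P(TS)\subset Z$, and consider
\[
\beta\colon Z\to\CP^2,\qquad \beta(x,[v])=[x\times v].
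\]
This map takes $Z\setminus Z_\R$ diffeomorphically to $\CP^2\setminus\RP^2$, and it collapses the lifts of the geodesics in $Z_\R$ to the points of $\RP^2$. Viewing $x\in\R^3$ as a linear form on $\C^3$, the fibre of $Z$ over $x$ is mapped isomorphically to the line $\ell_x=\{x=0\}$. Sections of $\beta^*\Oo(j)$ are functions of $(x,v)$ that are homogeneous of degree $j$ in $v$. Let $X$ be the complex vector field on $TS\otimes\C$ whose value at $(x,v)$ is the horizontal lift of $v$.

\begin{prp}\label{P:twistor}
For every Jacobi system there is a holomorphic vector bundle $\N\to\CP^2$ and a smooth isomorphism $\beta^*\N\cong F^\C\oplus(F^\C\otimes\beta^*\Oo(1))$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Local holomorphic sections of $\N(j)$ pull back to pairs $(J,P)$ that are holomorphic in $v$ and satisfy $\nabla_XJ=P$ and $\nabla_XP=-R_vJ$. In particular $\N|_{\ell_x}\cong F_x\otimes(\Oo\oplus\Oo(1))$, and $H^0(\N)\subset\ker\D\otimes\C$.
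\item At a real point $\gamma$ one has $\N_\gamma=E_\gamma\otimes\C$, and the isomorphism is given there by $J\mapsto(J,J')$.
\item The form $\omega$ is a nondegenerate holomorphic pairing $\Lambda^2\N\to\Oo(1)$, and complex conjugation defines a real structure on $\N$.
\item If $H^1(\N)=0$, then every smooth $h$ with $Ih=0$ lies in the image of $\D$.
\end{enumerate}
The construction is compatible with direct sums.
\end{prp}

The proof is given in Appendix \ref{A:twistor}.

\section{The charge of a Jacobi system}\label{S:charge}

A section $(J,P)$ of $\N(-1)$ has $J=0$, because $J$ is holomorphic of degree $-1$ in $v$, and so $P=\nabla_XJ=0$. Hence $H^0(\N(j))=0$ for $j<0$. Since $\N^*\cong\N(-1)$, Serre duality pairs $H^i(\N(j))$ with $H^{2-i}(\N(-j-4))$, and $H^2(\N(j))=0$ for $j\geq-3$. Let
\[
U,\qquad W,\qquad U^*
\]
denote the real parts of $H^1(\N(-3))$, $H^1(\N(-2))$ and $H^1(\N(-1))$.

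\begin{dfn}
The \emph{charge} of the Jacobi system is $b=\dim U$.
\end{dfn}

The Serre pairing is a nondegenerate symmetric form on $W$. Multiplication by $x\in\R^3$ gives a map $A_x\colon U\to W$ and its transpose $A_x^T\colon W\to U^*$. As multiplications commute,
\[
Q_{xy}=A_x^TA_y=A_y^TA_x
\]
is a symmetric form on $U$ that depends bilinearly on $x$ and $y$. These are the familiar monad data of a bundle on $\CP^2$, cf.\ \cite{Hu,Do}. We show that they solve the Jacobi equation.

\begin{prp}\label{P:monad}
After scaling the form on $W$ by a nonzero constant, there are isometric identifications $F_x=(A_xU)^\perp\subset W$, depending smoothly on $x\in\Ss^2$, with the following property. Along $y(t)=x\cos t+v\sin t$, the Jacobi field with $J(0)=0$ and $J'(0)=w$ is
\begin{equation}\label{E:J}
J(t)=\sin t\cdot\Pi_{y(t)}w,
\end{equation}
where $\Pi_y$ is the orthogonal projection of $W$ onto $F_y$. Moreover, $Q_{xx}$ is nondegenerate for $x\neq0$.
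\end{prp}
\begin{proof}
We have $H^0(\N(-1)|_{\ell_x})=F_x^\C$ and $H^1(\N(-1)|_{\ell_x})=0$. So restriction to $\ell_x$ gives an exact sequence
\[
0\to F_x\xrightarrow{\ \delta_x\ }W\xrightarrow{\ A_x^T\ }U^*\to0,
\]
which depends smoothly on $x$. Let $x,y$ be linearly independent, let $\gamma=\ell_x\cap\ell_y$, and let $s,s'$ be sections of $\N(-1)$ over $\ell_x$ and $\ell_y$. Connecting homomorphisms commute with cup products and with restriction to $\ell_x$. Therefore $\langle\delta_xs,\delta_ys'\rangle$ is the image of $\omega(s,s')\in\Oo(-1)_\gamma$ under the isomorphisms
\[
\Oo(-1)_\gamma\xrightarrow{\ \delta_y\ }H^1(\ell_x,\Oo(-2))\xrightarrow{\ \delta_x\ }H^2(\CP^2,\Oo(-3))=\C.
\]
This composition is natural under $\mathrm{SL}(3,\R)$, which is transitive on the pairs $(x,y)$. So it is a universal nonzero multiple of evaluation at $x\times y$, and we scale the multiple to be one.

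Now let $y=y(t)$ with $0<t<\pi$, so that $x\times y=\sin t\cdot x\times v$. At the vector $x\times v$, the sections $w\in F_x$ and $w'\in F_y$ are the Jacobi fields that vanish at $x$ and $y$ with derivatives $w$ and $w'$. Their symplectic product is $\langle J(t),w'\rangle$. Since $\omega(s,s')$ has degree $-1$, we get
\[
\langle\delta_xw,\delta_yw'\rangle=\langle J(t),w'\rangle/\sin t .
\]
Letting $t\to0$ shows that $\delta_x$ is isometric, and \eqref{E:J} follows. Finally, $A_x$ is injective and its image is the orthogonal complement of a definite subspace, so $Q_{xx}$ is nondegenerate.
\end{proof}

\begin{cor}\label{C:index}
The multiplicity of $y(t)$, $0<t<\pi$, as a conjugate point of $x$ is $\dim\ker Q_{xy(t)}$. The total number $\lambda$ of these conjugate points is the signature of $Q_{xx}$. In particular $\lambda\leq b$, with equality if and only if $W$ is positive definite.
\end{cor}
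\begin{proof}
A vector $w\in F_x$ has $\Pi_yw=0$ if and only if $w=A_y\xi$ with $Q_{xy}\xi=0$. For such a $\xi\neq0$ the vector $A_x\xi$ lies in $F_y$, so it has positive norm. Since $\dot y=(y\cos t-x)/\sin t$, we find
\[
Q_{x\dot y}(\xi,\xi)=-\langle A_x\xi,A_x\xi\rangle/\sin t<0.
\]
Thus along the path $Q_{xy(t)}$ from $Q_{xx}$ to $-Q_{xx}$ exactly $\lambda$ eigenvalues cross zero, all of them downwards.
\end{proof}

We call $\lambda$ the \emph{index} of the system. For a plane in $M$ it is the index of $M$, since $S$ itself has no conjugate points in $(0,\pi)$.

\begin{lem}\label{L:curv}
If $b=\lambda$, then $\nabla$ is the connection induced from $W$, and for unit vectors $v$
\begin{equation}\label{E:R}
R_v-1=3\,\Pi_xA_vQ_{xx}^{-1}A_v^T\quad\text{on }F_x .
\end{equation}
So $R_v-1$ is nonnegative of rank at most $b$, and its nonzero eigenvalues are those of
\begin{equation}\label{E:T}
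3\,Q_{xx}^{-1}\big(Q_{vv}-Q_{xv}Q_{xx}^{-1}Q_{xv}\big).
\end{equation}
\end{lem}
\begin{proof}
From $J''(0)=0$ and \eqref{E:J} we get $\nabla_t(\Pi_{y(t)}w)=0$ at $t=0$, which characterizes the induced connection. Next, $|J(t)|^2=t^2|w|^2-\frac13t^4\langle R_vw,w\rangle+O(t^5)$, whereas \eqref{E:J} and $A_y^Tw=\sin t\cdot A_v^Tw$ give
\[
|J(t)|^2=\sin^2t\,\big(|w|^2-\sin^2t\cdot Q_{yy}^{-1}(A_v^Tw,A_v^Tw)\big).
\]
This proves \eqref{E:R}. The bracket in \eqref{E:T} equals $A_v^T\Pi_xA_v$.
\end{proof}

If $b=\lambda$, we call a unit vector $v\in T_xS$ \emph{regular} if $R_v-1$ has rank $b$. By \eqref{E:R} this means $A_xU\cap A_vU=0$. For $b=\lambda=1$ every unit vector is regular, because $A_y\neq0$ for all $y\neq0$.

\begin{lem}\label{L:vanish}
Suppose that $b=\lambda$ and that $v$ is regular. Then $H^1(\N)=0$ and $\dim\ker\D\geq3r-b$, and every Jacobi field along the geodesic $\gamma$ tangent to $v$ extends to an element of $\ker\D$.
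\end{lem}
\begin{proof}
The ideal sheaf $\mathcal I$ of the point $\gamma=\ell_x\cap\ell_v$ has the Koszul resolution
\[
0\to\N(-2)\to\N(-1)\oplus\N(-1)\to\N\otimes\mathcal I\to0 .
\]
By regularity $(A_v^T,-A_x^T)\colon W\to U^*\oplus U^*$ is onto, and $H^2(\N(-2))=0$. Hence $H^1(\N\otimes\mathcal I)=0$. It follows that $H^0(\N)\to\N_\gamma$ is onto and that $H^1(\N)=0$. The exact sequence $0\to H^0(\N)\to H^0(\N|_{\ell_x})\to H^1(\N(-1))\to0$ then gives $\dim H^0(\N)=3r-b$.
\end{proof}

\section{Computing the charge, for systems of rank at most two}\label{S:compute}

Let $\tilde Y=T^1\Ss^2\cong\mathrm{SO}(3)$. It has two projections to $\Ss^2$, given by $x$ and by $x\times v$. The bundle $F\oplus F$ over $\tilde Y$ is a pullback under the first, and via $\mu_0$ it is also the pullback of $E$ under the second. Let $\nabla^F$ and $\nabla^E$ be connections on it that are pulled back in these two ways.

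Cutting $Z$ along $Z_\R$ gives a compact oriented manifold $\bar Z$ with interior $\CP^2\setminus\RP^2$, whose boundary is doubly covered by $\tilde Y$. For two connections on a complex bundle over $\tilde Y$, let $\cs(\nabla^0,\nabla^1)$ be one half of the integral of the Chern--Simons form that transgresses $\ch_2(\nabla^1)-\ch_2(\nabla^0)$. Real bundles are complexified first. We have $\cs(\nabla^0,\nabla^1)+\cs(\nabla^1,\nabla^2)=\cs(\nabla^0,\nabla^2)$. Moreover, $\cs$ vanishes if the connections differ by an automorphism homotopic to the identity, or if both are pulled back from the same bundle over a surface.

\begin{lem}\label{L:cs}
The charge is $b=-r-\cs(\nabla^F,\nabla^E)$. In particular, it is locally constant with respect to the $C^\infty$-topology on Jacobi systems.
\end{lem}
\begin{proof}
The bundle $\N$ has degree $r$, so the Riemann--Roch theorem gives $b=-\chi(\N(-1))=-\ch_2(\N)-r/2$. Equip $\beta^*\N$ with the connection induced by $\nabla$ and the Fubini--Study connection on $\Oo(1)$. Its $\ch_2$-form has integral $r/2$, as $F$ is a Euclidean bundle over a surface. Over $\tilde Y$ it is of type $\nabla^F$, whereas a connection pulled back from $\N$ is of type $\nabla^E$. Stokes' theorem on $\bar Z$ gives $\ch_2(\N)=r/2+\cs(\nabla^F,\nabla^E)$. The resulting expression for the integer $b$ is continuous in the system.
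\end{proof}

\begin{prp}\label{P:charge}
A Jacobi system of rank one and index zero has charge zero. A Jacobi system of rank two and index one has charge $3-2e^2$, where $2e$ is the Euler number of the pullback of $F$ to $\Ss^2$.
\end{prp}
\begin{proof}
Choose a complex structure $i$ on $E\to\Ss^2$ compatible with $\omega$. Let $V=0\oplus F$ be the Lagrangian subbundle of Jacobi fields that vanish at the foot point. The automorphism $(w,w')\mapsto-i(0,w)+(0,w')$ of $F\oplus F$ is block triangular with positive definite diagonal blocks, so it is homotopic to the identity. We may therefore assume that $F\oplus F=iV\oplus V$.

Along a geodesic $\gamma$ we get a loop of Lagrangian subspaces $V_t\subset E_\gamma$, which we parametrize by $\zeta=e^{2it}$. If $f(t)\in V_t$ has derivative $w(t)\in F_{\gamma(t)}$ at time $t$, then the Jacobi field $\dot f(t)$ has the value $-w(t)$ there. Hence
\begin{equation}\label{E:pos}
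\omega(f,\dot f)=|w|^2 .
\end{equation}
So the loop is positive, and its Maslov index is its intersection number $r+\lambda$ with $V_0$.

\smallskip
\emph{Step 1: a splitting for $r=2$ and $\lambda=1$.} By the Birkhoff normal form for loops of maximal totally real subspaces \cite{Gl,Oh}, there are integers $\kappa_1\geq\kappa_2$ with sum $3$, and a complex frame $\Theta_1,\Theta_2$ of $E_\gamma$, smooth on the closed unit disc and holomorphic inside, such that
\[
V_t=\R\,\zeta^{\kappa_1/2}\Theta_1(\zeta)\oplus\R\,\zeta^{\kappa_2/2}\Theta_2(\zeta).
\]
Suppose that $\kappa_2\leq0$. With $\Theta^1,\Theta^2$ the dual frame, the holomorphic covector $(1+\zeta^{-\kappa_2})\Theta^2$ is real on $V_t$. Its Hermitian dual $f$ is then a nonzero antiholomorphic disc with boundary values in $V_t$. Stokes' theorem gives $\oint\omega(f,df)\leq0$, contradicting \eqref{E:pos}. Thus $(\kappa_1,\kappa_2)=(2,1)$.

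It follows that the holomorphic discs with boundary values in $V_t$ that vanish at $0$ are the real multiples of $\zeta\Theta_1$. This line does not depend on the origin of $\gamma$. It depends smoothly on $\gamma$, being the kernel of an elliptic boundary problem with constant nullity. Its boundary values define a real line bundle $C_1\subset V$ over $\tilde Y$, and we let $C_2$ be the orthogonal complement in $V$. The lines $\C\,\Theta_1(s\zeta)$, $0\leq s\leq1$, deform $C_1\oplus iC_1$ into the pullback of a line subbundle of $E$.

The space of complements of a subbundle is contractible. So after an automorphism homotopic to the identity, both $L_j=C_j\oplus iC_j$ are pulled back from $E$, and $C_j$ turns inside $L_j$ by the angle $\kappa_j\pi$ in time $\pi$. For $r=1$ and $\lambda=0$ the same holds trivially, with $C_1=V$ and $\kappa_1=1$.

\smallskip
\emph{Step 2: line bundles.} Let $L\to\tilde Y$ be the pullback of a complex line bundle of degree $d$ under one of the two projections. A real line subbundle of $L$ determines a flat connection. On the double cover $\Ss^3$ of $\tilde Y$ the projection is a Hopf fibration, and the flat connection has a parallel section, which winds $\pm d$ times along each fibre. The Chern--Simons integral over $\Ss^3$ is $\pm d^2/2$, so
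\[
\cs(\text{flat},\text{pullback})=\varepsilon d^2/8
\]
for a sign $\varepsilon$. The two projections differ by a right translation of $\mathrm{SO}(3)$, so $\varepsilon$ is the same for both.

\smallskip
\emph{Step 3.} Let $\nabla^0$ be the flat metric connection on $F\oplus F$ for which both copies of each $C_j$ are parallel. A Hopf fibre over a geodesic corresponds to time $4\pi$, so $L_j$ has degree $\pm2\kappa_j$. Since $E\otimes\C=\bigoplus_j(L_j\oplus\bar L_j)$, Step 2 gives $\cs(\nabla^0,\nabla^E)=\varepsilon\sum\kappa_j^2$. For $r=2$ the bundle $(F\oplus F)^\C$ is a sum of four line bundles of degree $\pm2e$, whence $\cs(\nabla^0,\nabla^F)=2\varepsilon e^2$. For $r=1$ this term vanishes.

By Lemma \ref{L:cs}, a system of rank one and index zero has $b=-1-\varepsilon$. Such a system is given by $\RP^2\subset\RP^3$, and $b\geq0$. So $\varepsilon=-1$ and $b=0$. In the second case we get $b=-2+(4+1)-2e^2$.
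\end{proof}

\begin{cor}\label{C:one}
Let $M$ be $\pi$-periodic of index one, with the integral cohomology ring of $\CP^2$. Then every embedded plane in $M$ has charge one.
\end{cor}
\begin{proof}
Here $e$ is the normal Euler number of $S$. The generalized Whitney congruence \cite{Ya,KS} states that $e\equiv\mathcal P([S])+2\chi(S)\bmod4$, where $\mathcal P([S])$ is the self-intersection of an integral lift of $[S]\in H_2(M;\Z_2)$. As $\mathcal P([S])\in\{0,\pm1\}$ modulo $4$, we have $e\neq0$ and so $b\leq1$. Corollary \ref{C:index} gives $b\geq1$.
\end{proof}

\section{Deformations of totally geodesic planes}\label{S:deform}

Let $M$ be $\pi$-periodic of index $\lambda$. Denote by $\mathcal V\subset T^1M$ the set of unit vectors that are tangent to some plane of charge $\lambda$. Every sequence of planes has a subsequence that converges smoothly to a plane. So by Lemma \ref{L:cs} the set $\mathcal V$ is closed. The next theorem provides openness.

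\begin{thm}\label{T:deform}
Let $f\colon S\to M$ be a plane of charge $\lambda$, and let $v\in T_xS$ be regular. Then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\mathcal V$ is a neighbourhood of $df(v)$ in $T^1M$.
\item The set of tangent spaces at $f(x)$ of planes of charge $\lambda$ contains a submanifold of codimension at most $\lambda$ in the Grassmannian $\mathrm{Gr}_2(T_{f(x)}M)$.
\end{enumerate}
\end{thm}
\begin{proof}
Pull back the metric to a neighbourhood of the zero section $S\subset F$ by the normal exponential map. Near $Y$ the geodesic flow of this metric is a free action of $\R/\pi\Z$. Its orbit space $N$ is a manifold that contains $\Ss^2=p_0(Y)$ with normal bundle $E$. We identify $N$ with a neighbourhood of the zero section of $E$, and write $q$ for the map that sends a nonzero tangent vector to its oriented geodesic in $N$.

\smallskip
\emph{Step 1: approximate solutions.} The connection identifies $TF$ with the bundle $F\oplus F$ over $TS$. For a small section $z=(u,w)$ of $\mathcal A_0$ define
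\[
\iota_z\colon TS\to TF,\qquad\iota_z(x,v)=(x,v;u(x),w(v)).
\]
The geodesic spray $\Xi$ decomposes along $\iota_z$ as
\begin{equation}\label{E:spray}
\Xi\circ\iota_z=d\iota_z(\Xi_z)-\Hh(z),
\end{equation}
where $\Xi_z$ is a vector field on $TS$ and $\Hh(z)$ is tangent to the fibres $F\oplus F$. The first component of $\Hh(z)$ is $\nabla_vu-w(v)$. The second is quadratic in $v$, since the geodesic equation is quadratic in the velocity. So $\Hh$ is a nonlinear first order differential operator from $\mathcal A_0$ to $\mathcal A_1$. We have $\Hh(0)=0$, and by the Jacobi equation the linearization at $0$ is $\D$. If $\Hh(z)=0$, then $w=\nabla u$ and the graph of $u$ is totally geodesic.

The symbol of $\D$ at $\xi$ is multiplication by $\xi(v)$, which is injective. Hence $\D^*\D$ is elliptic. We apply the implicit function theorem to
\[
\D^*\Hh\colon C^{2,\alpha}(\mathcal A_0)\to C^{0,\alpha}(\mathcal A_0)\cap(\ker\D)^\perp .
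\]
It shows that the small solutions of $\D^*\Hh(z)=0$ form a manifold $\mathcal Z$ with $T_0\mathcal Z=\ker\D$. By elliptic regularity they are smooth, and convergence in $\mathcal Z$ is convergence in $C^\infty$.

\smallskip
\emph{Step 2: the approximate solutions are exact.} Let $z\in\mathcal Z$ and $h=\Hh(z)$. Put $q_z=q\circ\iota_z\colon Y\to E$, and let $p_z\colon Y\to\Ss^2$ be its composition with the bundle projection $\varpi$ of $E$. For small $z$ this is a circle bundle close to $p_0$. Let $X_z$ be the vector field on $Y$ obtained from $\Xi_z$ by dropping the radial component. Since $dq$ annihilates the spray and the radial direction, \eqref{E:spray} gives
\[
dq_z(X_z)=dq(h).
\]
Fix a complement of $\ker dp_0$ in $TY$, and let $\sigma_z$ be the inverse of the restriction of $dp_z$ to it. Then $X_z'=X_z-\sigma_z\,dp_z(X_z)$ is tangent to the fibres of $p_z$, and
\[
dq_z(X_z')=\mu_z\,h,\qquad\text{where}\quad\mu_z=(1-dq_z\,\sigma_z\,d\varpi)\circ dq|_{F\oplus F}.
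\]
The map $\mu_z(y)$ takes values in $\ker d\varpi=E_{p_z(y)}$. For $z=0$ it is the map $\mu_0$ of Section \ref{S:prelim}, and $X_0'$ generates the geodesic flow of $S$. Now $q_z$ maps each fibre of $p_z$ to a closed curve in a single fibre of $E$. Integrating its derivative along the flow of $X'_z$ gives
\[
\int_{p_z^{-1}(\gamma)}\mu_z(y)\,h(y)\,dt=0\qquad\text{for all }\gamma\in\Ss^2 .
\]
Thus $h$ lies in the kernel of a small perturbation of $I$, and $\D^*h=0$. By Lemma \ref{L:vanish} and Proposition \ref{P:twistor}(iv) we can apply Lemma \ref{L:xray}. It gives $h=0$ for all sufficiently small $z\in\mathcal Z$.

\smallskip
\emph{Step 3.} For these $z$ the graph of $u$ is a totally geodesic projective plane whose prime geodesics are closed of length $\pi$. By Theorem \ref{T:surfaces} it has curvature one. So it defines a plane in $M$, which has charge $\lambda$ by Lemma \ref{L:cs}.

By Lemma \ref{L:vanish} the map $\mathcal Z\to F_x\oplus F_x$, $z\mapsto(u(x),w(v))$, is a submersion at $0$. Hence so is $\mathcal Z\times TS\to TF$, $(z,y)\mapsto\iota_z(y)$, at $(0,v)$. This proves (i). It also shows that the condition $u(x)=0$ defines a submanifold of $\mathcal Z$ of dimension at least $2r-\lambda$. Elements of $\ker\D$ are determined by their value at $x$, so $z\mapsto w|_x$ immerses this submanifold in $\Hom(T_xS,F_x)$ near $0$. The latter space is a chart of the Grassmannian and has dimension $2r$. This proves (ii).
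\end{proof}

\section{Planes of charge one}\label{S:one}

\begin{prp}\label{P:one}
Let $M$ be simply connected and $\pi$-periodic of index one, with the integral cohomology ring of $\CP^m$, $m\geq2$. If $M$ contains a plane of charge one, then it is isometric to $\CP^m$ with the Fubini--Study metric.
\end{prp}

The proof first shows that $M$ has $\sec\geq1$ and large spherical rank, a situation studied by Schmidt, Shankar and Spatzier \cite{SSS}. The formulas of Section \ref{S:charge} then allow us to conclude directly.

\begin{proof}
All unit vectors tangent to a plane of charge one are regular. So $\mathcal V$ is nonempty, closed and open, and $\mathcal V=T^1M$. Lemma \ref{L:curv} gives $\sec\geq1$. By Theorem \ref{T:diam} it remains to show that the diameter is at least $\pi/2$.

Let $n=2m$ and $\rho(v)=\operatorname{Ric}(v,v)-(n-1)|v|^2$. On a plane of charge one $Q$ is a scalar product on $\R^3$, and by \eqref{E:T}
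\[
\rho(v)=3\,(Q_{xx}Q_{vv}-Q_{xv}^2)/Q_{xx}^2 .
\]
Thus $\rho$ is positive definite on $TM$. The numerator is constant along geodesics. Hence the cubic form $\dot\rho(v)=(\nabla_v\operatorname{Ric})(v,v)$ satisfies
\begin{equation}\label{E:rho}
\dot\rho(v)=-4\,\rho(v)\,Q_{xv}/Q_{xx}
\end{equation}
on the tangent spaces of every plane of charge one.

Fix $p\in M$. The complex quadric $\{\rho=0\}\subset\mathbb P(T_pM\otimes\C)$ is smooth and connected. Taking real and imaginary parts identifies it with the Grassmannian of oriented two-dimensional subspaces of $T_pM$. By \eqref{E:rho} and Theorem \ref{T:deform}(ii), $\dot\rho$ vanishes on a real hypersurface of this quadric, and hence on all of it. So $\dot\rho=-4\theta\rho$ for a smooth $1$-form $\theta$ on $M$, and $\theta(v)=Q_{xv}/Q_{xx}$ on every plane of charge one.

Since $\chi(M)\neq0$, we can choose $p$ to be a zero of $\theta$. By Corollary \ref{C:index}, the first conjugate point on every geodesic $\gamma_v$ from $p$ occurs at time $\pi/2$ and has multiplicity one.

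The rest is the classical argument of Allamigeon and Warner, cf.\ \cite[Ch.~5]{Be}. The map $v\mapsto\gamma_v(\pi/2)$ has constant rank $n-2$ on $T_p^1M$. The components of its fibres are circles without holonomy, so it factors through a circle bundle $T^1_pM\to H$ and an immersion $H\to M$. By the Gauss lemma $v\mapsto-\gamma_v'(\pi/2)$ maps $T^1_pM$ to the unit normal bundle of $H$. This map is an injective immersion between closed manifolds of equal dimension, hence a diffeomorphism. Use it to glue the open ball of radius $\pi/2$ in $T_pM$ to the open normal disc bundle of radius $\pi/2$ over $H$, along the geodesics $\gamma_v$. The two exponential maps define a local diffeomorphism from the resulting closed manifold to $M$. As $M$ is simply connected, it is a diffeomorphism. Hence the injectivity radius at $p$ is $\pi/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:four}]
Scale the metric so that the prime geodesics have length $\pi$. By Lemma \ref{L:index} the index is one, and by Theorem \ref{T:surfaces} the given surface is a plane. It has charge one by Corollary \ref{C:one}, so Proposition \ref{P:one} applies. For the last statement take the fixed point set of the conjugation.
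\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:main}

Let $M=\KP^m$, let $g_0$ be the symmetric metric, and put $\lambda=2^k-1$. The group $\Gamma$ fixes $p=[1:0:\dots:0]$, and $T_pM=T_1\oplus\dots\oplus T_m$ with $T_a=\K$. The standard units give a basis $e_{a\alpha}$, $\alpha\in\Z_2^k$, of $T_a$, where $e_{a0}$ is the real unit. The group acts on $e_{a\alpha}$ by a character $\epsilon_a\chi_\alpha$. Here $\epsilon_1,\dots,\epsilon_m$ are the coordinate characters of the factor $\Z_2^m$, and $\alpha\mapsto\chi_\alpha$ is an isomorphism onto the character group of the factor $\Z_2^k$.

These characters are distinct, so the basis is orthogonal for $g$ and for $g_0$. We identify $(T_pM,g)$ with $(T_pM,g_0)$ by the $\Gamma$-equivariant isometry that rescales each basis vector by a positive factor. Let $R$ and $R^0$ be the two curvature tensors at $p$.

Given some basis vectors, consider the fixed point component through $p$ of their common stabilizer. It is totally geodesic for both metrics. Its tangent space is spanned by the basis vectors whose characters are products of the given ones, and its diffeomorphism type can be read off from $g_0$. For distinct $a,b,c$ and $\alpha\neq\alpha'$ we get the following \emph{coordinate submanifolds}:
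\[
\begin{array}{ll}
\Ss^2&\text{tangent to }e_{a\alpha},\,e_{a\alpha'},\\
\RP^2&\text{tangent to }e_{a\alpha},\,e_{b\beta},\\
\RP^3&\text{tangent to }e_{a\alpha},\,e_{b\beta},\,e_{c\gamma},\\
\CP^2&\text{tangent to }e_{a\alpha},\,e_{a\alpha'},\,e_{b\beta},\,e_{b\beta'},\quad\text{where }\alpha+\alpha'=\beta+\beta'.
\end{array}
\]

\begin{lem}\label{L:period}
After scaling, $(M,g)$ is $\pi$-periodic of index $\lambda$. Every coordinate $\RP^2$ is a plane, every coordinate $\RP^3$ has index zero, and every coordinate $\CP^2$ is isometric to the Fubini--Study plane.
\end{lem}
\begin{proof}
By Theorem \ref{T:surfaces} the coordinate surfaces are Zoll. Any two basis vectors are tangent to one of them, so we can scale $g$ so that all their prime geodesics have length $\pi$. Let $\gamma$ be the geodesic tangent to a basis vector. Its normal bundle is the sum of its normal bundles in the coordinate surfaces that contain it. So all normal Jacobi fields along $\gamma$ have period $\pi$, and the time $\pi$ map of the geodesic flow fixes $\gamma'(0)$ with trivial differential. By Wadsley's theorem this map preserves a Riemannian metric on $T^1M$, so it is the identity.

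Each sphere containing $\gamma$ contributes one to the index, by Lemma \ref{L:index}, and each $\RP^2$ contributes zero. So $M$ has index $\lambda$, each coordinate $\RP^3$ has index zero, and each coordinate $\CP^2$ has index one. The latter contains a coordinate $\RP^2$, so Corollary \ref{C:one} and Proposition \ref{P:one} apply to it.
\end{proof}

\begin{lem}\label{L:start}
For $a\neq b$, the coordinate plane $S_{ab}$ tangent to $e_{a0},e_{b0}$ has charge $\lambda$, and all its unit vectors are regular.
\end{lem}
\begin{proof}
Its Jacobi system is the direct sum of its Jacobi systems in the coordinate submanifolds $\RP^3$ and $\CP^2$ that contain it. The former have charge zero by Proposition \ref{P:charge}. There are $\lambda$ of the latter. Each has charge one by Corollary \ref{C:one}, and on each of them $R_v-1$ has rank one.
\end{proof}

\begin{lem}\label{L:point}
We have $R=R^0$.
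\end{lem}
\begin{proof}
In a coordinate $\CP^2$, the two coordinate spheres are totally geodesic, so they are complex lines for both Fubini--Study metrics. These two lines, together with the orientation for which the intersection form is positive, determine the complex structure at $p$ up to sign. So $R$ and $R^0$ agree on the tangent space of every coordinate $\CP^2$.

By $\Gamma$-invariance, a component of $R$ or $R^0$ vanishes unless the product of the four characters is trivial. Four such basis vectors are either tangent to a coordinate $\CP^2$, or they are pairwise distinct and lie in one $T_a$. Hence $R-R^0=\sum_a\Delta^a$, where $\Delta^a$ is an algebraic curvature tensor on $T_a$ with $\Delta^a(\cdot,e_{a0})e_{a0}=0$.

For $v\in T_pM$ consider the symmetric form
\[
K_v(w,w')=\langle R(w,v)v,w'\rangle-|v|^2\langle w,w'\rangle+\langle v,w\rangle\langle v,w'\rangle,
\]
and define $K_v^0$ in the same way from $R^0$. Fix $a\neq b$, and let $v=x+e_{b0}$ with $x\in T_a$ close to $e_{a0}$. By Lemma \ref{L:start} and Theorem \ref{T:deform} we have $v/|v|\in\mathcal V$. So $K_v$ has rank at most $\lambda$ by Lemma \ref{L:curv}, and $K^0_v$ has rank $\lambda$. Their difference is $\langle\Delta^a(\cdot,x)x,\cdot\rangle$, so they agree on $T'\times T_pM$, where $T'=T_b\cap e_{b0}^\perp$. The space $T'$ has dimension $\lambda$, and on it $K_v^0$ is three times the metric. A symmetric form of rank at most $\lambda$ that is nondegenerate on $T'$ is determined by its values on $T'\times T_pM$. Therefore $\Delta^a(\cdot,x)x=0$ for an open set of $x\in T_a$, and $\Delta^a=0$.
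\end{proof}

By Lemma \ref{L:point}, on any plane of charge $\lambda$ through $p$ and for any unit vector $v$ of that plane at $p$, the operator $R_v-1$ has the eigenvalue $3$ with multiplicity $\lambda$. In particular $v$ is regular. So the nonempty closed set $\mathcal V\cap T^1_pM$ is open in $T_p^1M$ by Theorem \ref{T:deform}. Thus every geodesic from $p$ lies in a plane of charge $\lambda$.

Write such a geodesic as $y(t)=x\cos t+v\sin t$ in its plane. Choose a basis of $U$ with $Q_{xx}=1$, and let $\theta$ be the symmetric matrix $Q_{xv}$. By \eqref{E:T} we have $Q_{vv}=1+\theta^2$. Up to terms of order $t^2$,
\[
Q_{yy}=1+2t\theta,\qquad Q_{y\dot y}=\theta+t\theta^2,\qquad Q_{\dot y\dot y}=1+\theta^2-2t\theta .
\]
So at time $t$ the matrix \eqref{E:T} equals $3(1-4t\theta)+O(t^2)$. On the other hand, $\Gamma$ contains an element with differential $-1$ at $p$. Hence $\nabla R$ vanishes at $p$, and the eigenvalues of $R_{\dot y(t)}$ are constant up to order $t^2$. It follows that $\theta=0$.

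Consequently $Q_{yy}=Q_{\dot y\dot y}=1$ and $Q_{y\dot y}=0$ for all $t$. By \eqref{E:R}, $R_{\dot y}-1$ is three times the projection onto $A_{\dot y}U\subset F_y$. The sections $A_{\dot y}\xi$ are parallel, because their derivatives $-A_y\xi$ are orthogonal to $F_y$. So the Jacobi operator of $g$ is parallel along every geodesic from $p$, as is that of $g_0$.

Together with Lemma \ref{L:point} this shows that the pullbacks of $g$ and $g_0$ to $T_pM$ under their exponential maps coincide. Every geodesic from $p$ has its first conjugate point at time $\pi/2$, so the image of the open ball of radius $\pi/2$ is dense in $M$. On it $g$ is locally isometric to $g_0$. Hence $g$ is locally symmetric. As $M$ is simply connected, our identification of the tangent spaces extends to a global isometry by Cartan's theorem. This isometry is $\Gamma$-equivariant because its differential at $p$ is. \qed

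\section{A conjecture}\label{S:conj}

Theorem \ref{T:four} suggests that the group in Theorem \ref{T:main} is only needed to provide a first totally geodesic surface.

\begin{cnj}
A simply connected Besse manifold that contains a totally geodesic real projective plane is a compact rank one symmetric space.
\end{cnj}

For Zoll manifolds of type $\CP^m$, Proposition \ref{P:one} reduces the conjecture to showing that the plane has charge one. By Lemma \ref{L:cs} this is a topological question about the linearized geodesic flow. The splitting into line bundles that answers it in Proposition \ref{P:charge} is special to codimension two.

\begin{rem}
Any extension to Besse orbifolds has to allow for the weighted projective spaces discussed in \cite{ALR}. Indeed, for odd weights $a_0,a_1,a_2$ the real points of $\Ss^5$ project to a totally geodesic real projective plane in $\CP^2_a$.
\end{rem}

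\appendix

\section{Construction of the twistor bundle}\label{A:twistor}

We prove Proposition \ref{P:twistor}, adapting the blow-down construction of \cite{LM}; see also \cite{Ma,Ro}. It is convenient to allow slightly more general systems. Let $G_0,G_1$ be real vector bundles with connections over $S$. Let $\Phi(v)$ be an endomorphism of $G_0\oplus G_1$ whose component $G_j\to G_i$ is a homogeneous polynomial of degree $i-j+1$ in $v$. Assume that along every geodesic all solutions of $s'+\Phi(\gamma')s=0$ have period $\pi$. A Jacobi system is the case $G_0=G_1=F$ and $\Phi(v)(J,P)=(-P,R_vJ)$.

Let $\mathcal G=G_0^\C\oplus(G_1^\C\otimes\beta^*\Oo(1))$. The functions $x\times v$ are annihilated by $X$ and by the fibrewise operator $\bar\partial_v$. So these span the $(0,1)$-tangent bundle of $Z\setminus Z_\R\cong\CP^2\setminus\RP^2$. Since $\Phi$ is holomorphic in $v$, the operators $\bar\partial_v$ and $\nabla_X+\Phi$ define an integrable $\bar\partial$-operator on $\mathcal G$ over this set. We have to extend it across $\RP^2$.

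Take affine coordinates $(x_1,x_2)$ on $S$, and let $\tau=v_2/v_1$. In suitable affine coordinates on $\CP^2$,
\[
\beta(x_1,x_2,\tau)=(\tau,\,x_2-\tau x_1),\qquad\operatorname{Im}\beta=\operatorname{Im}\tau\cdot(1,-x_1).
\]
Thus $\beta$ is the real blow-up of $\CP^2$ along $\RP^2$. Call a smooth section \emph{flat} if it vanishes to infinite order along $Z_\R$, and \emph{almost holomorphic} if its image under $\bar\partial_v$ is flat. We use three facts.
\begin{enumerate}[label=(\alph*)]
\item A flat function descends to a smooth function on $\CP^2$, since the derivatives of $\beta^{-1}$ grow at most polynomially towards $\RP^2$.
\item By Borel's lemma, every smooth section over an open part of $Z_\R$ has an almost holomorphic extension. It is unique up to a flat section.
\item An almost holomorphic function whose restriction to $Z_\R$ is pulled back from $\RP^2$ descends to a smooth function. Indeed, by (b) it differs by a flat function from the pullback of an almost analytic extension to $\CP^2$.
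\end{enumerate}

Over a small open set $\Omega\subset\RP^2$ choose a basis of solutions along the corresponding geodesics, depending smoothly on the geodesic. By periodicity this is a frame of $\mathcal G$ over $\beta^{-1}(\Omega)$. Extend it almost holomorphically. For each member $s$ of the frame, $(\nabla_X+\Phi)s$ is almost holomorphic and vanishes on $Z_\R$, so it is flat. The $(0,1)$-coordinate fields of $\CP^2$ are combinations of $X$ and $\partial/\partial\bar\tau$ with coefficients that are smooth functions divided by $\operatorname{Im}\tau$. So the matrix of $\bar\partial$ in this frame has flat entries, and by (a) it extends smoothly across $\Omega$. By (c) the transition functions between two such frames descend as well.

We obtain a smooth bundle $\N$ on $\CP^2$ with $\beta^*\N=\mathcal G$, and a $\bar\partial$-operator on it that is integrable by continuity. The Koszul--Malgrange theorem makes $\N$ holomorphic. Properties (i) and (ii) hold by construction and continuity. By (c), morphisms of systems, the form $\omega$ and complex conjugation all descend smoothly. They are compatible with $\bar\partial$ on a dense set, hence everywhere. This gives (iii) and the compatibility with direct sums.

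For (iv), let $h=(h_1,h_2)$ satisfy $Ih=0$. By variation of constants, all solutions of
\[
J'=P+c\,h_1(\gamma'),\qquad P'=-R_{\gamma'}J+c\,h_2(\gamma'),\qquad c'=0
\]
have period $\pi$. This is a system of the above kind with $G_0=F\oplus\R$ and $G_1=F$, and its bundle is an extension of $\Oo$ by $\N$. If $H^1(\N)=0$, it has a holomorphic section with $c=1$. The components $J$ and $P$ of this section are polynomials of degrees $0$ and $1$ in $v$, and their real parts satisfy $\D(J,P)=h$. \qed

\section{Perturbations of the X-ray transform}\label{A:xray}

\begin{lem}\label{L:xray}
Suppose that every smooth $h$ with $Ih=0$ lies in the image of $\D$. Let $p_j\colon Y\to\Ss^2$ be circle bundles, let $X_j$ be vector fields tangent to their fibres, and let $\mu_j\colon F\oplus F\to p_j^*E$ be bundle maps. Assume that they converge in $C^\infty$ to $p_0$, to the geodesic vector field and to $\mu_0$. Put
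\[
I_jh(\gamma)=\int_{p_j^{-1}(\gamma)}\mu_j(y)\,h(y)\,dt,
\]
where $t$ is the flow parameter of $X_j$. Then for large $j$ the equations $I_jh=0$ and $\D^*h=0$ imply $h=0$.
\end{lem}
\begin{proof}
We follow \cite[Sect.~4]{FSU}. There are diffeomorphisms $\Psi_j\to\mathrm{id}$ of $Y$ with $p_j\Psi_j=p_0$. Let $\pi_j\colon Y\to S$ be the composition of $\Psi_j$ with the foot point projection $\pi_0$, and let $\phi_t$ be the geodesic flow of $S$. Then
\[
\langle I_j^*I_jh,h'\rangle=\int_Y\int_{\R/\pi\Z}B_j(y,t)\big(h|_{\pi_j\phi_ty},h'|_{\pi_jy}\big)\,dt\,dy
\]
for smooth bilinear forms $B_j$ that converge in $C^\infty$. The map $(y,t)\mapsto(\pi_0y,\pi_0\phi_ty)$ is a local diffeomorphism for $t\notin\pi\Z$, and near $t=0$ it gives signed polar coordinates around the diagonal of $S\times S$. Both properties persist for $\pi_j$, the second after a smooth change of the variables $(y,t)$.

So $I_j^*I_j$ is the sum of an operator with smooth kernel and of finitely many operators which in charts have the form
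\[
h\mapsto\int_{\Ss^1}\int_\R a_j(x,s,\eta)\,h(x+s\eta)\,ds\,d\eta ,
\]
with smooth, compactly supported, matrix valued amplitudes $a_j$. The kernels and the amplitudes converge in $C^\infty$. An operator of this form is a classical pseudodifferential operator of order $-1$ with principal symbol $2\pi\int a_j(x,0,\eta)\,\delta(\xi\cdot\eta)\,d\eta$, and its full symbol depends continuously on $a_j$. Hence $I_j^*I_j\to I^*I$ in the norm of operators $L^2\to H^1$. The principal symbol of $I^*I$ at $(x,\xi)$ is a positive multiple of the quadratic form $h\mapsto\sum|\mu_0(x,v)h(v)|^2$, summed over the two unit vectors $v$ with $\xi(v)=0$.

Let $\Lambda=(1+\nabla^*\nabla)^{1/2}$ on $\mathcal A_0$, and consider the self-adjoint operator
\[
\mathcal L=I^*I+\D\Lambda^{-3}\D^*
\]
of order $-1$. Both summands have nonnegative symbols. If the symbol of the first annihilates $h$, then the polynomial $h$ vanishes on $\ker\xi$. It is then divisible by $\xi$, so it lies in the image of the symbol of $\D$. If the symbol of the second annihilates $h$ too, then $h=0$. Hence $\mathcal L$ is elliptic.

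An element $h$ of its kernel is smooth and satisfies $Ih=0$ and $\D^*h=0$. By assumption it lies in the image of $\D$, so it vanishes. Thus $\mathcal L\colon L^2\to H^1$ is an isomorphism, and for large $j$ so is $I_j^*I_j+\D\Lambda^{-3}\D^*$.
\end{proof}

\begin{thebibliography}{LiSch}

\bibitem[ALR]{ALR} M.~Amann, C.~Lange, M.~Radeschi, \emph{Odd-dimensional orbifolds with all geodesics closed are covered by manifolds}, Math. Ann. 380 (2021); arXiv:1811.10320.

\bibitem[Be]{Be} A.~L. Besse, \emph{Manifolds all of whose geodesics are closed}, Ergeb. Math. Grenzgeb. 93, Springer, 1978.

\bibitem[BP]{BP} J.~Bohr, G.~P. Paternain, \emph{The transport Oka--Grauert principle for simple surfaces}, J. \'Ec. polytech. Math. 10 (2023).

\bibitem[Di]{Di} J.~Dittmer, \emph{The Berger conjecture for three dimensional manifolds}, arXiv:2610.41006.

\bibitem[Do]{Do} S.~K. Donaldson, \emph{Instantons and geometric invariant theory}, Comm. Math. Phys. 93 (1984).

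\bibitem[FSU]{FSU} B.~Frigyik, P.~Stefanov, G.~Uhlmann, \emph{The X-ray transform for a generic family of curves and weights}, J. Geom. Anal. 18 (2008); arXiv:math/0702065.

\bibitem[GaGo]{GaGo} J.~Gasqui, H.~Goldschmidt, \emph{Radon transforms and the rigidity of the Grassmannians}, Ann. of Math. Stud. 156, Princeton Univ. Press, 2004.

\bibitem[Gl]{Gl} J.~Globevnik, \emph{Perturbation by analytic discs along maximal real submanifolds of $\C^N$}, Math. Z. 217 (1994).

\bibitem[Gr]{Gr} L.~W. Green, \emph{Auf Wiedersehensfl\"achen}, Ann. of Math. 78 (1963).

\bibitem[GG1]{GG1} D.~Gromoll, K.~Grove, \emph{On metrics on $S^2$ all of whose geodesics are closed}, Invent. Math. 65 (1981).

\bibitem[GG2]{GG2} D.~Gromoll, K.~Grove, \emph{A generalization of Berger's rigidity theorem for positively curved manifolds}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987).

\bibitem[Hu]{Hu} K.~Hulek, \emph{Stable rank-2 vector bundles on $\mathbb P_2$ with $c_1$ odd}, Math. Ann. 242 (1979).

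\bibitem[KS]{KS} T.~K\'alm\'an, A.~Sz\H{u}cs, \emph{On double points of immersed surfaces}, Topology Appl. 123 (2002).

\bibitem[Ki]{Ki} K.~Kiyohara, \emph{Riemannian metrics with periodic geodesic flows on projective spaces}, Japan. J. Math. 13 (1987).

\bibitem[Ko]{Ko} K.~Kodaira, \emph{A theorem of completeness of characteristic systems for analytic families of compact submanifolds of complex manifolds}, Ann. of Math. 75 (1962).

\bibitem[LM]{LM} C.~LeBrun, L.~J. Mason, \emph{Zoll manifolds and complex surfaces}, J. Differential Geom. 61 (2002).

\bibitem[LS]{LS} C.~Li, K.~Song, \emph{Zoll manifolds of type $\CP^n$ with entire Grauert tubes}, arXiv:2501.15682.

\bibitem[LiSch]{LiSch} S.~Lin, B.~Schmidt, \emph{Real projective spaces with all geodesics closed}, Geom. Funct. Anal. 27 (2017).

\bibitem[Ma]{Ma} L.~J. Mason, \emph{Global anti-self-dual Yang--Mills fields in split signature and their scattering}, J. Reine Angew. Math. 597 (2006).

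\bibitem[Oh]{Oh} Y.-G. Oh, \emph{Riemann--Hilbert problem and application to the perturbation theory of analytic discs}, Kyungpook Math. J. 35 (1995).

\bibitem[OAI]{OAI} OpenAI, \emph{The metric Blaschke theorem}, preprint (2026), github.com/openai/math.

\bibitem[Pr]{Pr} C.~Pries, \emph{Geodesics closed on the projective plane}, Geom. Funct. Anal. 18 (2009).

\bibitem[RW]{RW} M.~Radeschi, B.~Wilking, \emph{On the Berger conjecture for manifolds all of whose geodesics are closed}, Invent. Math. 210 (2017).

\bibitem[Ro]{Ro} F.~Rochon, \emph{On the uniqueness of certain families of holomorphic disks}, Trans. Amer. Math. Soc. 363 (2011).

\bibitem[SSS]{SSS} B.~Schmidt, K.~Shankar, R.~Spatzier, \emph{Positively curved manifolds with large spherical rank}, Comment. Math. Helv. 91 (2016).

\bibitem[Ts]{Ts} C.~Tsukamoto, \emph{Infinitesimal Blaschke conjectures on projective spaces}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981).

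\bibitem[Wa]{Wa} A.~W. Wadsley, \emph{Geodesic foliations by circles}, J. Differential Geom. 10 (1975).

\bibitem[Ya]{Ya} Y.~Yamada, \emph{An extension of Whitney's congruence}, Osaka J. Math. 32 (1995).

\end{thebibliography}

\end{document}
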